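\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\dl}[1]{\,\frac{d#1}{#1}}

\begin{document}
\title[Calder\'on-Zygmund operators on von Neumann algebras]
{A $T(1)$ theorem and maximal weak type $(1,1)$ estimates of Calder\'on-Zygmund operators on semifinite von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $T(1)$ theorem and the maximal weak type $(1,1)$ inequality for Calder\'on-Zygmund operators of non-convolution type on an arbitrary semifinite von Neumann algebra. The only structure required is a semigroup of positive $L_1$-$L_\infty$ contractions. No metric, doubling condition, filtration or dilation is used, and the constants depend neither on the algebra nor on the semigroup.
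\end{abstract}

\maketitle

\section{Introduction}

This paper concerns singular integrals on von Neumann algebras that have no underlying metric space. Noncommutative Calder\'on-Zygmund (CZ) theory began with operator-valued functions on $\R^d$ \cite{M,Pa}, and its $L_1$ estimates rely on the cubes of $\R^d$. We show that a semigroup can take the place of the cubes.

We start with the setting. Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and put $\cS=L_1(\M)\cap\M$. A \emph{Dunford-Schwartz map} is a positive linear map on $\cS$ which is contractive for $\|\cdot\|_1$ and $\|\cdot\|_\infty$. Fix a semigroup $P_t=e^{-tL}$ of such maps, strongly continuous on $L_2(\M)$. It need not be symmetric, unital or completely positive. The resolvent
$$R_t=(1+tL)^{-1}=\int_0^\infty e^{-s}P_{ts}\,ds$$
serves as the average at scale $t$. Pointwise bounds on kernels are replaced by an order relation: for linear maps $K,Q$ on $\cS$ we write
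$$K\prec Q\quad\text{if}\quad -Qf\le Kf\le Qf\ \text{ for all positive }f\in\cS.$$

\begin{definition}
Let $0<\gamma\le1$. A weakly measurable family $(K_t)_{t>0}$ of linear maps on $\cS$ is a \emph{standard kernel} if it satisfies the size condition
\begin{equation}\label{size}
K_t\prec R_t
\end{equation}
and, for $s\le t$, the regularity condition
\begin{equation}\label{reg}
K_t(1-R_s)\prec (s/t)^\gamma R_t,\qquad (1-R_s)K_t\prec (s/t)^\gamma R_t.
\end{equation}
Its \emph{truncated singular integrals} are
$$T_{a,b}=\int_a^bK_t\dl t,\qquad 0<a\le b<\infty.$$
The kernel satisfies the \emph{testing conditions} if, for all $a\le t$ and $f\in\cS$,
\begin{gather}
\|T_{a,t}R_tf\|_1\le\|f\|_1,\qquad \|R_tT_{a,t}f\|_\infty\le\|f\|_\infty,\label{test}\\
R_tT_{a,t}R_t\prec R_{2t}.\label{wbp}
\end{gather}
\end{definition}

The inequalities \eqref{test} test the operator and its adjoint on bumps of a single scale. They correspond to $T1,T^*1\in\mathrm{BMO}$ in the theorem of David and Journ\'e \cite{DJ}, while \eqref{wbp} is the weak boundedness property. Up to a constant factor, every standard CZ operator on $\R^d$ with real kernel, acting on operator-valued functions, satisfies \eqref{size}--\eqref{wbp}; see Remark \ref{euclid}.

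For operator-valued functions on $\R^d$, the weak type $(1,1)$ inequality is due to Parcet \cite{Pa}, and a simpler decomposition was found in \cite{CCP}. Maximal truncations were treated by Hong, Lai and Xu \cite{HLX} and, for non-convolution kernels, by Hong, Lai, Ray and Xu \cite{HLRX}. Recent work reaches convolution kernels that are rough \cite{La} or satisfy only H\"ormander's condition \cite{HWWX}. These weak type results use Cuculescu's projections \cite{Cu} for a dyadic filtration. On other algebras, weak type estimates have come from transference, as in \cite{CPSZ,HWWX}, or concern particular classes such as Schur multipliers \cite{Ti}. The intrinsic theories \cite{GJP,JMPX} give $L_\infty$-BMO estimates, under additional structural assumptions, for operators that are already bounded on $L_2$. To our knowledge, neither a weak type $(1,1)$ theorem nor a $T(1)$ theorem was available on a general algebra. Our main result provides both.

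\begin{thm}\label{main}
Let $(K_t)$ be a standard kernel satisfying the testing conditions. Then the following hold, with constants depending only on $\gamma$ and $p$.
\begin{itemize}
\item[(i)] For $1<p<\infty$ and all $a\le b$,
$$\|T_{a,b}f\|_p\le C_\gamma\frac{p^2}{p-1}\|f\|_p.$$
\item[(ii)] The family $(T_{a,b})$ is of weak type $(1,1)$: given $f\in L_1(\M)$ and $\lambda>0$, there is a projection $e\in\M$ with
$$\sup_{0<a<b<\infty}\|e(T_{a,b}f)e\|_\infty\le\lambda\quad\text{and}\quad\tau(e^\perp)\le C_\gamma\frac{\|f\|_1}{\lambda}.$$
It is also of weak type $(p,p)$ for $1<p<2$.
\item[(iii)] For $2\le p<\infty$,
$$\big\|{\sup_{a<b}}^+T_{a,b}f\big\|_p\le C_{\gamma,p}\|f\|_p.$$
If moreover $R_tT_{a,t}\prec R_{2t}$ for all $a\le t$, this holds for $1<p<\infty$.
\end{itemize}
\end{thm}

The maps $K_t$ are not required to commute with the semigroup. For commutative $\M$, part (i) is a $T(1)$ theorem on an arbitrary measure space, whereas the semigroup $T(1)$ theorems of \cite{Be,FrK} are set on doubling spaces. The convolution case gives a singular integral counterpart of the maximal ergodic theorems of Yeadon \cite{Ye} and Junge and Xu \cite{JX}.

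\begin{thm}\label{erg}
Let $k:(0,\infty)\to\mathbb C$ satisfy
$$|k(t)|\le\frac1t,\qquad |k(t)-k(s)|\le\frac{|t-s|^\gamma}{t^{1+\gamma}}\ \ \Big(|t-s|\le\frac t2\Big),\qquad\sup_{a<b}\Big|\int_a^bk\Big|\le1,$$
and let $H_{a,b}=\int_a^bk(t)P_t\,dt$. Then $(H_{a,b})$ is of weak type $(1,1)$ and of strong type $(p,p)$ for $1<p<\infty$. If the improper integral $\int_0^\infty k$ converges at both ends, then $H_{a,b}f$ converges bilaterally almost uniformly as $a\to0$ and $b\to\infty$, for every $f\in L_p(\M)$ with $1\le p<\infty$.
\end{thm}

This applies, for instance, to the Poisson semigroup of a free group and to the $q$-Ornstein-Uhlenbeck semigroups. When a dilation exists, $L_p$ bounds for $p>1$ can be transferred from the line (cf. \cite{JLMX}). That route does not give the weak type, since conditional expectations are unbounded on weak $L_1$.

\begin{remark}
For $1<p<2$ we do not know whether the extra hypothesis in Theorem \ref{main}(iii) can be removed, as it can on $\R^d$ by \cite{HLRX}. Marcinkiewicz interpolation is not available for maximal families of non-positive maps \cite{CaRi}. Also, the testing conditions are necessary for (i) in the situation of Remark \ref{euclid}, but we make no such claim for a general semigroup.
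\end{remark}

The proof has two parts, an $L_2$ estimate and a passage from $L_2$ to $L_1$. The second rests on the following CZ decomposition.

\begin{prop}\label{cz}
Let $f\in\cS_+$, $\lambda>0$ and $0<\eta<N$. There exist $g,D\in\cS_+$, a projection $e$, and finitely many scales $t_l$ and self-adjoint elements $y_l\in\cS$, such that
$$g\le\lambda,\qquad \|g\|_1+\lambda\tau(e^\perp)+\tau(eDe)+\sum_l\|y_l\|_1\le C_\gamma\|f\|_1,$$
and such that, for every standard kernel and all $\eta\le a\le b\le N$,
$$-D\le T_{a,b}(f-g)-\sum_lT_{a\wedge t_l,\,b\wedge t_l}R_{t_l}y_l\le D.$$
\end{prop}

Compared with the classical decomposition there is one more part, the bumps $R_{t_l}y_l$, and these are what the testing conditions control. We obtain $g$ from an obstacle problem for a small fractional power of $L$. The use of a fractional obstacle problem for weak type estimates is due to Ouyang, Spector and Stockdale \cite{OSS}, and was developed for sub-Markovian semigroups in \cite{CJLL}; see also \cite{Ou}. Those works concern commutative Riesz transforms, for which the bad part vanishes off a small set because the gradient is local. No such locality is available here. Instead, we show that the spectral projections of the solution behave like Cuculescu's projections, being adapted to the resolvents up to an error that is summable in $L_1$ (Lemma \ref{tent}). These projections also drive the $L_2$ estimate. There we follow the Coifman-Meyer reduction to a Carleson embedding \cite{CM}, and obtain the Carleson condition by an argument of John-Nirenberg type.

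Throughout, $C$ and $c$ denote positive constants depending only on $\gamma$.

\section{Preliminaries}

\subsection{Noncommutative $L_p$-spaces}
See \cite{PX} for background. We abbreviate $-x\le h\le x$ to $\pm h\le x$. This implies $\|h\|_p\le\|x\|_p$, and $\pm Kh\le Qx$ whenever $K\prec Q$. For maps, $Q\le Q'$ means that $Q'-Q$ is positive. The relation $\prec$ is stable under sums, products and $L_2$-adjoints.

A map on $\cS$ which is bounded for $\|\cdot\|_1$ and $\|\cdot\|_\infty$ has an adjoint of the same kind. It therefore extends to every $L_p(\M)$, and normally to $\M$. Note that $(K_t^*)$ satisfies \eqref{size}--\eqref{wbp} relative to $(P_t^*)$ whenever $(K_t)$ does relative to $(P_t)$.

Suppose that $\psi_i(0)=0$ and $\sum_i|\psi_i(s)-\psi_i(t)|^2\le|s-t|^2$ on $\R^2$. Expanding in spectral projections gives, for self-adjoint $x,y\in L_2(\M)$ and $\beta\in\M$,
\begin{equation}\label{lip}
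\sum_i\|\psi_i(x)\beta-\beta\psi_i(y)\|_2^2\le\|x\beta-\beta y\|_2^2.
\end{equation}

\subsection{Noncommutative maximal norms}
We write $\|\sup_i^+x_i\|_p$ for the norm of $L_p(\M;\ell_\infty)$. For self-adjoint $x_i$ it is the infimum of $\|x\|_p$ over all $x$ with $\pm x_i\le x$ for every $i$. We use three facts from \cite[Section 2]{JX}. The norm is the supremum of the norms of the finite subfamilies. The spaces form a complex interpolation scale. Finally, for a finite family,
\begin{equation}\label{dual}
\big\|{\sup_i}^+x_i\big\|_2\le C\sup\Big\{\Big|\sum_i\tau(x_iy_i)\Big|:\ y_i\in\cS_+,\ \Big\|\sum_iy_i\Big\|_2\le1\Big\}.
\end{equation}

For $\lambda>0$ put
$$\m\big((x_i);\lambda\big)=\inf\big\{\tau(e^\perp):\ e\text{ a projection},\ \sup_i\|ex_ie\|_\infty\le\lambda\big\}.$$
If $x_i=\sum_jx_i^j$ with convergence in some $L_p$, then taking infima of projections gives
\begin{equation}\label{subadd}
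\m\Big((x_i);\sum_j\lambda_j\Big)\le\sum_j\m\big((x_i^j)_i;\lambda_j\big).
\end{equation}
A family of maps $(T_i)$ is of \emph{strong type} $(p,p)$ if it is bounded from $L_p(\M)$ to $L_p(\M;\ell_\infty)$. It is of \emph{weak type} $(p,p)$ if $\m((T_if);\lambda)$ is at most a constant times $\lambda^{-p}\|f\|_p^p$. Strong type implies weak type.

\subsection{Almost uniform convergence}
A net $(x_i)$ converges to $x$ \emph{bilaterally almost uniformly} (b.a.u.) if there are projections $e$, with $\tau(e^\perp)$ arbitrarily small, such that $\|e(x_i-x)e\|_\infty\to0$. If $(T_i)$ is of weak type $(p,p)$, the set of $f\in L_p(\M)$ for which $T_if$ converges b.a.u. is closed. This is the noncommutative Banach principle; see \cite{CLS} and the argument in \cite[Section 4]{HLRX}.

\subsection{Resolvents}
On $L_2(\M)$ we have $R_t\to1$ strongly as $t\to0$. As $t\to\infty$, $R_t$ converges strongly to the projection $R_\infty$ onto the fixed points of the semigroup. For $0<s\le t\le\infty$ with $s$ finite, define the Dunford-Schwartz map
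$$\Psi_{s,t}=\frac st+\Big(1-\frac st\Big)R_t.$$
The resolvent identity gives
\begin{equation}\label{res}
R_t=R_s\Psi_{s,t}\quad(s\le t),\qquad (1-R_s)R_t=\frac stR_s(1-R_t)\quad(0<s,t<\infty).
\end{equation}
It also shows that $t\mapsto R_t$ is smooth in operator norm on $L_1(\M)$ and on $\M$. The first formula in \eqref{res} implies
\begin{equation}\label{harnack}
R_s\le\frac tsR_t,\qquad R_sR_t\le2R_sR_{2t}\le4R_{2t}\qquad(s\le t<\infty).
\end{equation}
Let $M_t=\gamma\int_t^\infty(t/s)^\gamma R_s\dl s$, again a Dunford-Schwartz map. By \eqref{harnack} and \eqref{reg},
\begin{gather}
R_t+R_{2t}+R_tM_t\le CM_t,\label{M1}\\
(1-R_t)T_{a,b}\prec CM_t,\qquad T_{a,b}(1-R_t)\prec CM_t\qquad(t\le a\le b).\label{M2}
\end{gather}
Both $R_t$ and $M_t$ are averages of the ergodic means $\frac1s\int_0^sP_r\,dr$. Hence the maximal ergodic theorems of \cite{Ye} and \cite[Section 4]{JX} give the following.

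\begin{lemma}\label{yeadon}
The families $(R_t)$ and $(M_t)$ are of weak type $(1,1)$ and of strong type $(p,p)$ for $p>1$, with constants depending only on $p$. Dually, $\|\sum_lM_{t_l}y_l\|_2\le C\|\sum_ly_l\|_2$ for all $t_l>0$ and $y_l\in\cS_+$.
\end{lemma}

We shall also use
$$\Delta_r=R_r(1-R_r)=-r\partial_rR_r,\qquad\Lambda_r=3R_r^2-2R_r^3.$$
They satisfy $-r\partial_r\Lambda_r=6\Delta_r^2$ and $1-\Lambda_r=(1-R_r)^2(1+2R_r)$. Since $R_r$ is a contraction on $L_2$, we have
$$-r\partial_r\|R_rf\|_2^2=2\operatorname{Re}\langle(1-R_r)R_rf,R_rf\rangle\ge\|\Delta_rf\|_2^2.$$
The same holds for the adjoint semigroup, and $1-R_\infty=6\int_0^\infty\Delta_r^2\dl r$. Therefore
\begin{equation}\label{sq}
\frac1{36}\|f-R_\infty f\|_2^2\le\int_0^\infty\|\Delta_rf\|_2^2\dl r\le\|f\|_2^2.
\end{equation}

\subsection{Some auxiliary lemmas}
The first lemma says that a dominated map acts on slowly varying elements almost as a multiplication.

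\begin{lemma}\label{kadison}
If $K\prec Q$ for a Dunford-Schwartz map $Q$, then for self-adjoint $x\in\cS$,
$$\|Kx-K(1)x\|_2^2\le4\tau\big(x(x-Qx)\big).$$
\end{lemma}
\begin{proof}
The maps $Q_\pm=(Q\pm K)/2$ are positive, hence completely positive on the unital $C^*$-algebra generated by $x$. Write either of them there as $V^*\pi(\cdot)V$ with $\|V\|\le1$. Then $Q_\pm x-Q_\pm(1)x=V^*(\pi(x)V-Vx)$, so
$$|Q_\pm x-Q_\pm(1)x|^2\le Q_\pm(x^2)-Q_\pm(x)x-xQ_\pm(x)+xQ_\pm(1)x.$$
The traces of the two right-hand sides add up to at most $2\tau(x(x-Qx))$. Since $K=Q_+-Q_-$, the claim follows.
\end{proof}

The second lemma replaces the Riesz decomposition property, which fails for operators.

\begin{lemma}\label{split}
Let $x,z\in\cS_+$ and $\pm h\le x+z$. Then $h=y+h'$, where $\pm y\le z$ and $\pm h'\le3x+z/2$.
\end{lemma}
\begin{proof}
Put $v=(x+z)^{1/2}$. There are contractions $A,B$ and $W=W^*$ in $\M$ such that $x^{1/2}=Av$, $z^{1/2}=Bv$, $h=vWv$, and $A^*A+B^*B$ is the support of $v$. Thus
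$$h=(x^{1/2}A+z^{1/2}B)\,W\,(A^*x^{1/2}+B^*z^{1/2}).$$
Take $y=z^{1/2}BWB^*z^{1/2}$. The other diagonal term lies between $\pm x$, and the sum of the two cross terms lies between $\pm(2x+z/2)$.
\end{proof}

The third lemma is an $L_1$ form of \eqref{sq}.

\begin{lemma}\label{stopsq}
Let $h\in\cS_+$, and let $(q_r)_{r\in I}$ be a piecewise constant family of projections on an interval $I$, with $q_r(R_rh+R_r^2h)q_r\le\mu$. Then
$$\int_I\|q_r(\Delta_rh)q_r\|_2^2\dl r\le8\mu\|h\|_1.$$
\end{lemma}
\begin{proof}
We may take $\mu=1$. Let $\varphi(x)=\tau(x-\log(1+x))$ for $x\in\cS_+$. The function $x-\log(1+x)$ is convex, increasing and zero at $0$, so Dunford-Schwartz maps decrease $\varphi$. For $0\le s\le1$ put
$$F(s)=\varphi(R_rh-s\Delta_rh),\qquad B_s=1+(1-s)R_rh+sR_r^2h.$$
Then $F(1)\le F(0)$. Since $\|B_s^{1/2}q_r\|_\infty^2\le2$,
$$F''(s)=\|B_s^{-1/2}(\Delta_rh)B_s^{-1/2}\|_2^2\ge\tfrac14\|q_r(\Delta_rh)q_r\|_2^2.$$
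Taylor's formula now gives
$$\tfrac18\|q_r(\Delta_rh)q_r\|_2^2\le-F'(0)=-r\partial_r\varphi(R_rh).$$
Integrate, using $0\le\varphi(R_rh)\le\|h\|_1$.
\end{proof}

\section{The noncommutative Calder\'on-Zygmund decomposition}

In this section we prove Proposition \ref{cz} and construct the stopping projections. Put $\delta=\gamma/2$. Given $N>0$, $0<\rho\le1/4$ and an integer $n\ge0$, let $t_l=\rho^lN$ for $l\ge0$, and $t_{-1}=\infty$.

\begin{lemma}\label{obst}
Let $f\in\cS_+$ and $\lambda>0$. There exist $g,u\in\cS_+$, a number $0<\epsilon\le N^{-\delta}$ and a function $0\le w(s)\le s^{-\delta}$, integrable for $ds/s$, such that
\begin{equation}\label{dec}
f=g+\epsilon u+\int_0^\infty(u-R_su)\,w(s)\dl s,
\end{equation}
with $g\le\lambda$ and $\lambda\tau(\operatorname{supp}u)\le\|g\|_1\le\|f\|_1$. Moreover, for $0\le l\le n$ put
$$x_l=t_l^{-\delta}u,\qquad q_l=\chi_{[0,\lambda]}(x_l),\qquad v_l=\int_{t_l}^{t_{l-1}}s^{-\delta}R_su\dl s.$$
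Then, with $C$ independent of $\rho$,
\begin{gather}
v_l+R_{2t_l}f\le C(\lambda+x_l),\qquad R_{2t_l}x_l\le Cv_l,\label{ob1}\\
\sum_l\tau(q_lv_l)+\sum_l\tau(x_l-R_{t_l}x_l)\le C\|f\|_1.\label{ob2}
\end{gather}
\end{lemma}
\begin{proof}
By Kato's formula \cite{Ka}, the resolvent $\Phi_t=(1+t^\delta L^\delta)^{-1}$ is given by
$$\Phi_t=\int_0^\infty\omega(s/t)R_s\dl s,\qquad\omega(s)=\frac{\sin\pi\delta}{\pi\,(s^\delta+s^{-\delta}+2\cos\pi\delta)}.$$
Here $\int_0^\infty\omega(s)\dl s=1$ and $c\min(s,s^{-1})^\delta\le\omega(s)\le\min(s,s^{-1})^\delta$. Define $\sigma$ by $\sigma^\delta=t_n^\delta/2$, and let
$$\kappa=\sigma^{-\delta},\qquad\epsilon=N^{-\delta}/2,\qquad w(s)=\kappa\,\omega(s/\sigma).$$
By \eqref{lip}, the map
$$u\mapsto(\kappa+\epsilon)^{-1}(f+\kappa\Phi_\sigma u-\lambda)_+$$
is a strict contraction in $L_2$. It preserves the closed set of all $u\ge0$ with $\|u\|_p\le\|f\|_p/\epsilon$ for $p=1,\infty$. Let $u$ be its fixed point there, and put $g=\min(f+\kappa\Phi_\sigma u,\lambda)$. Then
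$$f=g+\epsilon u+\kappa(1-\Phi_\sigma)u,$$
which is \eqref{dec}. By functional calculus, $\lambda\operatorname{supp}u\le g\le\lambda$. Taking traces gives $\tau(g)\le\tau(f)$.

Fix $l\le n$. Let $\theta=(\sigma/t_l)^\delta\le1/2$ and $G_l=\theta+(1-\theta)\Phi_{t_l}$. The resolvent identity for $L^\delta$ reads $\kappa G_l(1-\Phi_\sigma)=t_l^{-\delta}(1-\Phi_{t_l})$. Applying $G_l$ to \eqref{dec} therefore yields
$$G_lf+\Phi_{t_l}x_l=G_lg+\epsilon G_lu+x_l.$$
Now $G_lf\ge\frac12\Phi_{t_l}f$ and $\epsilon G_lu\le\frac12(x_l+\Phi_{t_l}x_l)$, so
$$\Phi_{t_l}(f+x_l)\le2G_lg+3x_l.$$
Put $V_l=v_0+\dots+v_l$. The lower bound for $\omega$ and \eqref{harnack} give
\begin{equation}\label{key}
V_l+R_{2t_l}f\le C(G_lg+x_l).
\end{equation}
This proves the first inequality in \eqref{ob1}. The second holds because $R_{2t_l}\le2R_s$ for $2t_l\le s\le4t_l$.

The projections $q_l$ decrease with $l$. Set $q_{n+1}=1-\operatorname{supp}u$. Summation by parts and \eqref{key} give
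\begin{align*}
\sum_{l=0}^n\tau(q_lv_l)&=\sum_{l=0}^n\tau\big((q_l-q_{l+1})V_l\big)+\tau(q_{n+1}V_n)\\
&\le C\lambda\tau(\operatorname{supp}u)+C\tau(G_ng)\le C\|f\|_1.
\end{align*}
Finally, $\tau(u-R_su)$ is nonnegative and increases with $s$ by \eqref{res}, and $w(s)\ge cs^{-\delta}$ for $s\ge\sigma$. Hence the second sum in \eqref{ob2} is at most $C\int_0^\infty\tau(u-R_su)w(s)\dl s$. By \eqref{dec} this is at most $C\|f\|_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cz}]
Apply Lemma \ref{obst} with $t_n\le\eta$ and a ratio $\rho$ to be fixed shortly. By \eqref{ob1} and $\lambda q_l^\perp\le x_l$,
$$v_l\le2q_lv_lq_l+2q_l^\perp v_lq_l^\perp\le2q_lv_lq_l+Cx_l.$$
In view of \eqref{ob1} and \eqref{ob2}, there are thus $Y_l\in\cS_+$ and a constant $C_0\ge1$, independent of $\rho$, with
\begin{equation}\label{Y}
\delta^{-1}x_l+v_l+R_{t_l}x_l\le C_0x_l+Y_l,\qquad\sum_l\tau(Y_l)\le C\|f\|_1.
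\end{equation}
We fix $\rho$ by $\rho^{\delta}=1/B$, where $B=6C_0$.

The part of \eqref{dec} that the kernel conditions do not control at scale $t_l$ is
$$W_l=\int_{t_l}^\infty R_su\,w(s)\dl s=\sum_{i\le l}R_{t_i}d_i,\qquad d_i=\int_{t_i}^{t_{i-1}}\Psi_{t_i,s}u\,w(s)\dl s.$$
Since $\Psi_{t_i,s}\le1+R_s$, we get $0\le d_i\le C_0x_i+Y_i$ from \eqref{Y}.

Write $\Psi_l=\Psi_{t_l,t_{l-1}}$, and let all elements with index $-1$ be zero. Define
$$z_l=\tfrac12(\Psi_lz_{l-1}+BY_{l-1}+Y_l),\quad\text{so that}\quad\sum_l\tau(z_l)\le C\|f\|_1.$$
We construct by induction self-adjoint $y_l,h_l$ such that
\begin{equation}\label{ind}
\Psi_lh_{l-1}+d_l=h_l-y_l,\qquad\pm y_l\le2z_l,\qquad\pm h_l\le Bx_l+z_l.
\end{equation}
Suppose $h_{l-1}$ is given. By \eqref{Y},
$$\Psi_lx_{l-1}\le C_0x_{l-1}+Y_{l-1}\le B^{-1}C_0x_l+Y_{l-1}.$$
Therefore $\pm(\Psi_lh_{l-1}+d_l)\le2C_0x_l+2z_l$, and Lemma \ref{split} yields \eqref{ind}. In particular $\sum_l\|y_l\|_1\le C\|f\|_1$. Applying $R_{t_l}$ to the identity in \eqref{ind} and summing, we obtain
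\begin{equation}\label{W}
W_l=R_{t_l}h_l-\sum_{i\le l}R_{t_i}y_i.
\end{equation}

Now let $(K_t)$ be a standard kernel, and let $t_{l+1}<t\le t_l$ with $l\le n$. By \eqref{dec},
$$f-g+W_l=\Big(\epsilon+\int_{t_l}^\infty w(s)\dl s\Big)u+\int_0^{t_l}(1-R_s)u\,w(s)\dl s.$$
From \eqref{size}, \eqref{reg} and \eqref{harnack} we have $K_t\prec CR_{2t_l}$, and $K_t(1-R_s)\prec C(s/t_l)^\gamma R_{2t_l}$ for $s\le t_l$. Since $\delta<\gamma$, it follows that
$$\pm K_t(f-g+W_l)\le CR_{2t_l}x_l.$$
Also $\pm K_tR_{t_l}h_l\le4R_{2t_l}(Bx_l+z_l)$. Together with \eqref{W} and \eqref{ob1}, these give
$$\pm K_t\Big(f-g-\sum_{i:\,t_i\ge t}R_{t_i}y_i\Big)\le C(v_l+R_{2t_l}z_l).$$
Integrating over $[a,b]$ proves the proposition with $D=C\sum_l(v_l+R_{2t_l}z_l)$ and $e=q_n$. Indeed, $\tau(eDe)\le C\|f\|_1$ by \eqref{ob2}.
\end{proof}

We turn to the stopping projections. From now on $t_l=4^{-l}N$.

\begin{definition}
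A \emph{tent} of length $n$ is a sequence of $\tau$-finite projections $\zeta_0\le\dots\le\zeta_n$. Its \emph{cost} is
$$|\zeta|=\tau(\zeta_n)+\sum_{l=0}^n\|\zeta_l-R_{t_l}\zeta_l\|_1.$$
We write $I_n=(t_{n+1},N]$, and $\zeta(r)=\zeta_l$ for $t_{l+1}<r\le t_l$.
\end{definition}

\begin{lemma}\label{tent}
For $f\in\cS_+$, $\lambda>0$ and $n\ge0$ there is a tent $\zeta$ of length $n$ with
$$|\zeta|\le C\frac{\|f\|_1}\lambda\quad\text{and}\quad\zeta(r)^\perp(R_rf+R_r^2f)\zeta(r)^\perp\le\lambda\quad(r\in I_n).$$
\end{lemma}
\begin{proof}
Take $\zeta_l=q_l^\perp$ in Lemma \ref{obst}, with $\rho=1/4$. By \eqref{ob1} and \eqref{harnack}, the second inequality holds with $C\lambda$ on the right, which suffices after rescaling $\lambda$. Also $\tau(\zeta_n)\le\|f\|_1/\lambda$.

Fix $l$ and abbreviate $R=R_{t_l}$. We have
$$\zeta_l-R\zeta_l=\big(\zeta_l-\zeta_lR(\zeta_l)\zeta_l\big)-q_lR(\zeta_l)-\zeta_lR(\zeta_l)q_l.$$
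The first term on the right is positive, with trace $\tau(\zeta_l-R\zeta_l)+\tau(q_lR\zeta_l)$. The functional $y\mapsto\tau(y-Ry)$ is positive, and $\lambda\zeta_l\le x_l$. Hence
\begin{equation}\label{adapt}
\|\zeta_l-R\zeta_l\|_1\le\lambda^{-1}\tau(x_l-Rx_l)+3\|q_lR(\zeta_l)\|_1.
\end{equation}
Write $\zeta_l=\sum_{i\le l}p_i$, where $p_0=\zeta_0$ and $p_i=\zeta_i-\zeta_{i-1}$. Then $\lambda p_i\le x_i=4^{-\delta(l-i)}x_l$. By the Cauchy-Schwarz inequality and \eqref{ob1},
\begin{align*}
\|q_lR(p_i)\|_1&\le\tau(q_lRp_i)^{1/2}\tau(p_i)^{1/2}\\
&\le C2^{-\delta(l-i)}\big(\lambda^{-1}\tau(q_lv_l)+\tau(p_i)\big).
\end{align*}
Sum over $i\le l\le n$, and use \eqref{adapt} and \eqref{ob2}.
\end{proof}

\section{The $L_2$ estimates}

Let $(K_t)$ satisfy \eqref{size}--\eqref{wbp}. This section proves the following.

\begin{prop}\label{L2}
The family $(T_{a,b})$ is of strong type $(2,2)$ with constant $C$. In particular, $\|T_{a,b}f\|_2\le C\|f\|_2$.
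\end{prop}

Fix $0<\eta<N$ and put $T=T_{\eta,N}$. For $0<r\le N$ let $\Theta_r=\Delta_rTR_r$. Split $T$ into its scales below and above $r$. Apply the testing conditions and \eqref{M1} to the first part, and \eqref{M1} and \eqref{M2} to the second. This gives
\begin{equation}\label{theta}
\Theta_r\prec CM_r,\qquad\|(1-\Lambda_r)TR_ry\|_1\le C\|y\|_1.
\end{equation}
Define $\beta_r=\Theta_r(1)$ for $r\le N$, and $\beta_r=0$ for $r>N$. These elements are self-adjoint, and $\|\beta_r\|_\infty\le C$.

\begin{lemma}\label{para}
{\rm(a)} For $r\le N$, $r\le t\le\infty$ and $y\in\cS$,
$$\|\Delta_rTR_ty-\beta_rR_ty\|_2\le C(r/t)^{\gamma/4}\|y\|_2.$$

{\rm(b)} Given self-adjoint $y_0,\dots,y_n\in\cS$, put
$$Z=\sum_l(1-\Lambda_{t_l})TR_{t_l}y_l,\qquad X_r=\sum_{l:\,t_l\ge r}R_{t_l}y_l.$$
Then $\|Z\|_1\le C\sum_l\|y_l\|_1$, and
$$\int_0^\infty\|\Delta_rZ-\beta_rX_r\|_2^2\dl r\le C\sum_l\|y_l\|_2^2.$$
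\end{lemma}
\begin{proof}
(a) We may assume that $y=y^*$ and $t<\infty$. We have $\Delta_rTR_ty=\Theta_r\Psi_{r,t}y$, and $\|\Psi_{r,t}y-R_ty\|_2\le2(r/t)\|y\|_2$. By \eqref{res}, the operator $(1-R_s)R_t$ has norm at most $2\min(1,s/t)\le2(s/t)^{\gamma/2}$ on $L_2$. Consequently
$$\|(1-M_r)R_ty\|_2\le4(r/t)^{\gamma/2}\|y\|_2.$$
Now apply Lemma \ref{kadison} with $x=R_ty$, using \eqref{theta}.

(b) The $L_1$ bound follows from \eqref{theta}. By \eqref{res},
$$\Delta_r\Lambda_t=\frac rtR_r^2(3-2R_t)\Delta_t,\qquad\Delta_r(1-\Lambda_t)=\frac tr(1-R_r)^2(1+2R_t)\Delta_t.$$
Let $t\le N$. For $r\le t$ use the first identity and (a), and for $r>t$ use the second identity. As $\Theta_t$ is bounded on $L_2$, we find
$$\|\Delta_r(1-\Lambda_t)TR_ty-\chi_{\{r\le t\}}\beta_rR_ty\|_2\le C\min(r/t,t/r)^{\gamma/4}\|y\|_2.$$
Schur's test finishes the proof.
\end{proof}

The next lemma is the Carleson condition.

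\begin{lemma}\label{carleson}
Every tent $\zeta$ of length $n$ satisfies
$$\int_{I_n}\|\zeta(r)\beta_r\|_2^2\dl r\le C|\zeta|.$$
\end{lemma}
\begin{proof}
Let $\Gamma$ be the best constant for this $n$. It is finite because the $\beta_r$ are bounded. Given $\zeta$, put $y_0=\zeta_0$ and, for $1\le l\le n$,
$$y_l=\zeta_l-\Psi_{t_l,t_{l-1}}\zeta_{l-1}=\zeta_l-\zeta_{l-1}+\tfrac34(1-R_{t_{l-1}})\zeta_{l-1}.$$
Then $\|y_l\|_\infty\le1$, so $\sum_l\|y_l\|_2^2\le\sum_l\|y_l\|_1\le|\zeta|$. Form $Z$ and $X_r$ as in Lemma \ref{para}(b). The sum defining $X_r$ telescopes to $R_{t_l}\zeta_l$ when $t_{l+1}<r\le t_l$. Moreover, $\|R_{t_l}\zeta_l-\zeta_l\|_2^2\le\|R_{t_l}\zeta_l-\zeta_l\|_1$. Hence
\begin{equation}\label{JN}
\|Z\|_1\le C|\zeta|,\qquad\int_{I_n}\|\Delta_rZ-\beta_r\zeta(r)\|_2^2\dl r\le C|\zeta|.
\end{equation}

Let $\mu\ge1$, and let $\zeta'$ be the tent given by Lemma \ref{tent} for $|Z|$ at level $\mu$. Then $|\zeta'|\le C|\zeta|/\mu$. Lemma \ref{stopsq}, applied to the positive and negative parts of $Z$, gives
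$$\int_{I_n}\|\zeta'(r)^\perp(\Delta_rZ)\zeta'(r)^\perp\|_2^2\dl r\le C\mu|\zeta|.$$
Since $\Delta_rZ$ is self-adjoint, its remaining blocks are controlled by
$$\|\zeta'(r)\Delta_rZ\|_2\le\|\zeta'(r)\beta_r\|_2+\|\Delta_rZ-\beta_r\zeta(r)\|_2.$$
Combining these estimates with \eqref{JN}, we arrive at
$$\int_{I_n}\|\beta_r\zeta(r)\|_2^2\dl r\le C\mu|\zeta|+C\Gamma|\zeta'|\le C\Big(\mu+\frac\Gamma\mu\Big)|\zeta|.$$
Thus $\Gamma\le C(\mu+\Gamma/\mu)$. Choosing $\mu$ large gives $\Gamma\le C$.
\end{proof}

The Carleson embedding theorem fails for general operator weights. It does hold up to a commutator, and Lemma \ref{para} will control that commutator.

\begin{lemma}\label{embed}
Let $h\in\cS_+$, and let $(X_r)$ be piecewise continuous with $0\le X_r\le R_rh$. Then
$$\int_0^N\|\beta_rX_r\|_2^2\dl r\le C\|h\|_2^2+C\int_0^N\|[\beta_r,X_r]\|_2^2\dl r.$$
\end{lemma}
\begin{proof}
It suffices to bound the integral over $I_n$, uniformly in $n$. For $i\in\mathbb Z$ let $h_i=h\chi_{(2^{i-2},\infty)}(h)$, and let $\zeta^i$ be the tent of $h_i$ at level $2^{i-2}$. Then
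$$\sum_i4^i|\zeta^i|\le C\sum_i2^i\|h_i\|_1\le C\|h\|_2^2,\qquad\zeta^i(r)^\perp X_r\zeta^i(r)^\perp\le2^{i-1}.$$
So $p=\chi_{[2^i,\infty)}(X_r)$ satisfies $\|\zeta^i(r)^\perp p\|_\infty^2\le1/2$. It follows that $\|\xi\|_2^2\le2\|\zeta^i(r)\xi\|_2^2$ whenever $\xi=p\xi$.

Take a Lipschitz function $\psi$ with $\chi_{[2,4]}\le\psi\le\chi_{[1,5]}$, and apply this to $\xi=\psi(2^{-i}X_r)\beta_r$. We obtain
$$\|\psi(2^{-i}X_r)\beta_r\|_2^2\le4\|\zeta^i(r)\beta_r\|_2^2+4\|[\beta_r,\psi(2^{-i}X_r)]\|_2^2.$$
Multiply by $4^i$, sum over $i$ and integrate. The left side dominates $c\int_{I_n}\|X_r\beta_r\|_2^2\dl r$, because $s^2\le16\sum_i4^i\psi(2^{-i}s)^2$ for $s\ge0$. The first term on the right is bounded by Lemma \ref{carleson}. The second is bounded by \eqref{lip}, since
\begin{equation*}
\sum_i4^i|\psi(2^{-i}s)-\psi(2^{-i}t)|^2\le C|s-t|^2.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{L2}]
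We first bound $T$ itself. Let $f\in\cS_+$. Then
$$\Lambda_rf=R_\infty f+6\int_r^\infty R_t(1-R_t)\Delta_tf\dl t,\qquad\Lambda_rf-R_rf=(2R_r-1)\Delta_rf.$$
So Lemma \ref{para}(a), Young's inequality and \eqref{sq} give
$$\int_0^N\|\Delta_rT\Lambda_rf-\beta_rR_rf\|_2^2\dl r\le C\|f\|_2^2.$$
The element $\Delta_rT\Lambda_rf$ is self-adjoint. Taking skew-adjoint parts therefore gives the same bound for $[\beta_r,R_rf]$. Lemma \ref{embed} now yields
\begin{equation}\label{sqT}
\int_0^N\|\Delta_rT\Lambda_rf\|_2^2\dl r\le C\|f\|_2^2,
\end{equation}
which extends to all $f\in L_2(\M)$. In the weak sense,
$$T=\Lambda_NT\Lambda_N+6\int_0^N(\Delta_r^2T\Lambda_r+\Lambda_rT\Delta_r^2)\dl r.$$
The first term is bounded by \eqref{wbp}. The integral is bounded by the Cauchy-Schwarz inequality, \eqref{sq}, \eqref{sqT} and their adjoint versions. Thus $\|Tf\|_2\le C\|f\|_2$.

For the maximal inequality, take $\eta=t_n$. Let $y_0,\dots,y_n\in\cS_+$ with $\|\sum_ly_l\|_2\le1$, so that also $\sum_l\|y_l\|_2^2\le1$. Form $Z$ and $X_r$ as in Lemma \ref{para}(b). By \eqref{res},
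$$0\le X_r\le R_rh,\qquad h=\sum_l(y_l+R_{t_l}y_l),$$
and $\|h\|_2\le C$ by Lemma \ref{yeadon}. As $\Delta_rZ$ is self-adjoint, Lemmas \ref{para}(b) and \ref{embed} give $\int_0^\infty\|\Delta_rZ\|_2^2\dl r\le C$, in the same way as above. Since $R_\infty Z=0$, it follows from \eqref{sq} that $\|Z\|_2\le C$. Hence
$$\Big\|\sum_l\Lambda_{t_l}TR_{t_l}y_l\Big\|_2=\Big\|T\sum_lR_{t_l}y_l-Z\Big\|_2\le C.$$
On the other hand, for $\eta\le t\le N$ we have the Cotlar-type relation
$$T_{t,N}-\Lambda_tTR_t=T_{t,N}(1-R_t)+(1-\Lambda_t)T_{t,N}R_t-\Lambda_tT_{\eta,t}R_t\prec CM_t,$$
by \eqref{wbp}, \eqref{M1} and \eqref{M2}. With Lemma \ref{yeadon} we conclude that $\|\sum_lT_{t_l,N}y_l\|_2\le C$.

By \eqref{dual}, the family $(T_{t_l,N}^*)_l$ is of strong type $(2,2)$. The hypotheses are invariant under adjoints, so the same holds for $(T_{t_l,N})_l$. Finally, $T_{t,t_l}\prec CR_{t_l}$ for $t_{l+1}<t\le t_l$, and $T_{a,b}=T_{a,N}-T_{b,N}$. As $n$ and $N$ are arbitrary, the proposition follows.
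\end{proof}

\section{Proof of Theorem \ref{main}}

We first estimate the maximal truncations of a bump. For $\eta\le t\le N$, \eqref{M2} gives
\begin{equation}\label{cotlar}
T_{t,N}-R_tT_{\eta,N}+R_tT_{\eta,t}=(1-R_t)T_{t,N}\prec CM_t.
\end{equation}

\begin{lemma}\label{bump}
Let $0<s\le\infty$ and let $y\in\cS$ be self-adjoint. There is a positive $z$ with $\|z\|_1\le C\|y\|_1$ such that
$$\pm T_{a\wedge s,\,b\wedge s}R_sy\le M_az+M_bz\qquad(0<a\le b<\infty).$$
\end{lemma}
\begin{proof}
Put $h=R_sy$ and $z_0=|y|+R_s|y|$. For finite $t\le s$ we have $h=R_t\Psi_{t,s}y$, and both $h$ and $\Psi_{t,s}y$ lie between $\pm z_0$. Let $\eta\le t\le N\le s$ with $N$ finite. Then \eqref{cotlar}, \eqref{wbp} and \eqref{test} give
$$\pm(T_{t,N}h-R_tT_{\eta,N}h)\le CM_tz_0,\qquad\|T_{\eta,N}h\|_1\le\|y\|_1.$$
By Proposition \ref{L2}, the elements $T_{\eta,N}h$ have a weak cluster point $Z$ in $L_2$ as $\eta\to0$. Here we take $N=s$ if $s<\infty$, and $N=1/\eta$ otherwise. Clearly $\|Z\|_1\le\|y\|_1$. In the limit we obtain
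\begin{align*}
\pm(T_{t,s}h-R_tZ)&\le CM_tz_0&&\text{if }t\le s<\infty,\\
\pm\big(T_{a,b}h-(R_a-R_b)Z\big)&\le C(M_a+M_b)z_0&&\text{if }s=\infty.
\end{align*}
In both cases $z=C(|Z|+z_0)$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Let $f\in\cS_+$ and $\lambda>0$, and fix $\eta<N$. Take $g,D,e,t_l,y_l$ from Proposition \ref{cz}. Let $z$ be the sum of the elements that Lemma \ref{bump} attaches to the pairs $(t_l,y_l)$. Then $\|z\|_1\le C\|f\|_1$, and
$$\pm(T_{a,b}f-T_{a,b}g)\le D+M_az+M_bz\qquad(\eta\le a\le b\le N).$$
We treat $(T_{a,b}g)$ by Proposition \ref{L2}, using $\|g\|_2^2\le C\lambda\|f\|_1$. We treat $(M_tz)$ by Lemma \ref{yeadon}, and $eDe$ by Chebyshev's inequality. Taking the infimum of $e$ and the three resulting projections gives
\begin{equation}\label{finite}
\m\big((T_{a,b}f)_{\eta\le a\le b\le N};C\lambda\big)\le C\|f\|_1/\lambda.
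\end{equation}
By linearity this holds for every $f\in\cS$.

Since the maps are not positive, we cannot remove the restriction on $a,b$ by taking a weak limit of projections. We argue by density instead. Let $f\in\cS$ be self-adjoint, and write
$$f=h+R_\infty f+f',\qquad h=(R_\eta-R_s)f.$$
Choose $\eta$ small and $s$ large, so that $\|f'\|_2^2\le\lambda\|f\|_1$. The full family $(T_{a,b}f')$ is controlled by Proposition \ref{L2}. The family $(T_{a,b}R_\infty f)$ is controlled by Lemmas \ref{bump} and \ref{yeadon}.

For $h$, split each $T_{a,b}$ according to the ranges of scales $(0,\eta]$, $[\eta,N]$ and $[N,\infty)$. Since $h=R_\eta(f-\Psi_{\eta,s}f)$, Lemmas \ref{bump} and \ref{yeadon} apply to the first range. The estimate \eqref{finite} applies to the second. For $t\ge s$, \eqref{reg} gives $\|K_th\|_\infty\le2(s/t)^\gamma\|f\|_\infty$. So the third range contributes at most $\lambda$ in operator norm, once $N$ is large. Altogether,
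$$\m\big((T_{a,b}f)_{a\le b};C\lambda\big)\le C\|f\|_1/\lambda\qquad(f\in\cS).$$

A general $f\in L_1(\M)$ is a sum $\sum_{j\ge0}f_j$ with $f_j\in\cS$ and $\|f_j\|_1\le2\cdot4^{-j}\|f\|_1$. Apply the last estimate to $f_j$ at level $2^{-j}\lambda$, and use \eqref{subadd}. This proves the weak type $(1,1)$. For $1<p<2$, split a positive $f$ spectrally at height $\lambda$. Then use the weak type $(1,1)$ for the upper part and Proposition \ref{L2} for the lower part.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i) and (iii)]
By (ii), the maps $T_{a,b}$ and their adjoints are uniformly bounded from $L_1(\M)$ to $L_{1,\infty}(\M)$. Part (i) follows from Proposition \ref{L2} by interpolation and duality.

For (iii), fix $\eta<N$ and let $t$ range over $[\eta,N]$. By (i) and Lemma \ref{yeadon}, the family $(R_tT_{\eta,N})_t$ is of strong type $(p,p)$ for $1<p<\infty$. By \eqref{cotlar}, the strong type $(p,p)$ of $(T_{t,N})_t$ is therefore equivalent to that of $(R_tT_{\eta,t})_t$, with constants independent of $\eta$ and $N$. The latter family is of strong type $(2,2)$ by Proposition \ref{L2}, and of strong type $(\infty,\infty)$ by \eqref{test}. Complex interpolation settles the case $2\le p<\infty$. If $R_tT_{\eta,t}\prec R_{2t}$, then Lemma \ref{yeadon} applies to this family for every $p>1$.
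\end{proof}

\begin{remark}\label{euclid}
We check that the classical operators are covered. Let $k$ be the kernel of an $L_2$-bounded standard CZ operator on $\R^d$, with H\"older exponent $\gamma<1$. Taking real and imaginary parts, assume that $k$ is real. Fix a smooth $\phi\ge0$, supported in $[1/2,1]$, with $\int\phi(s)\dl s=1$. Let $K_t$ have kernel $k(x,y)\phi(|x-y|/t)$, and let $(P_t)$ be the Poisson semigroup. Conditions \eqref{size}--\eqref{wbp} are then bounds on scalar kernels, so they pass to operator-valued functions. By scaling we may take $t=1$. Constants in this remark depend on $d$ and on the operator.

The kernel $G$ of $R_1$ is radially decreasing. It is comparable to $|z|^{-d-1}$ at infinity, and to $|z|^{1-d}$ near $0$ (to $\log(1/|z|)$ if $d=1$). This gives \eqref{size}. The kernels in \eqref{reg} are $O(s^\gamma)$ for $|x-y|\le2$, and $O(s|x-y|^{-d-1})$ elsewhere, which gives \eqref{reg}.

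The operators $T_{a,1}$ are uniformly bounded on $L_q(\R^d)$ for $1<q<\infty$, and they enlarge supports by at most $1$. Take $q$ close to $1$, so that $G\in L_q$. Cutting $G$ into unit cubes yields \eqref{test}. It also yields
$$|\langle T_{a,1}G(\cdot-y),G(\cdot-x)\rangle|\lesssim G(x-y)$$
when $r=|x-y|$ is large. For bounded $r$, cut each copy of $G$ at radius $r/4$. The inner parts have $L_1$ norm $\lesssim\min(1,r^dG(x-y))$, and we pair them by the size condition. The outer parts have $L_{q'}$ norm $\lesssim G(x-y)$. So the displayed bound holds for all $r$, which is \eqref{wbp}.
\end{remark}

\section{Proof of Theorem \ref{erg}}

We may assume that $k$ is real. With $\phi$ as in Remark \ref{euclid}, put
$$k_t(s)=k(s)\phi(s/t),\qquad K_t=\int_0^\infty k_t(s)P_s\,ds.$$
The map $R_t$ corresponds in the same way to $\mathsf e_t(s)=t^{-1}e^{-s/t}\chi_{\{s>0\}}$. Products correspond to convolutions, and a pointwise bound between such functions implies the relation $\prec$ between the maps.

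Clearly $|k_t|\le C\mathsf e_t$. For $r\le t$ we also have
$$|k_t-k_t*\mathsf e_r|\le C(r/t)^\gamma\mathsf e_t.$$
On $[0,2t]$ this follows from the H\"older continuity of $k_t$. For $s>2t$ the left side is at most $Ct^{-1}e^{-(s-t)/r}\le Ce^{-t/r}\mathsf e_t(s)$.

The map $T_{a,t}$ corresponds to $k\vartheta$, where $\vartheta(s)=\int_a^t\phi(s/r)\dl r$. The function $\vartheta$ is supported in $(0,t]$ and has total variation at most $2$. Integration by parts and the cancellation of $k$ give
$$|(k\vartheta)*\mathsf e_t(s)|=\mathsf e_t(s)\Big|\int_0^sk(r)\vartheta(r)e^{r/t}\,dr\Big|\le C\mathsf e_t(s).$$
Thus $R_tT_{a,t}=T_{a,t}R_t\prec CR_t$. By \eqref{harnack}, a fixed multiple of $(K_t)$ satisfies all the hypotheses of Theorem \ref{main}, including the extra one in (iii). Since
$$H_{a,b}-T_{a,b}\prec C(R_a+R_b),$$
the maximal inequalities follow from Theorem \ref{main} and Lemma \ref{yeadon}.

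Now suppose that $\int_0^\infty k$ converges, and let $f\in\cS$. Then $H_{a,b}R_\infty f=(\int_a^bk)R_\infty f$ converges in operator norm. The same is true of $H_{a,b}h$ for $h=(R_\eta-R_s)f$, where $0<\eta<s<\infty$. Indeed, $\|P_th-h\|_\infty=O(t)$, which gives convergence as $a\to0$. At infinity, the size and regularity of $k$ show that translation by $r>0$ changes $k\chi_{[b,b']}$ by at most $C(r/b)^\gamma$ in $L_1(\R)$. Therefore
$$\|H_{b,b'}h\|_\infty\le\|(k\chi_{[b,b']})*(\mathsf e_\eta-\mathsf e_s)\|_{L_1(\R)}\|f\|_\infty\le C(s/b)^\gamma\|f\|_\infty.$$
The elements $h+R_\infty f$ are dense in $L_2(\M)$. By the Banach principle, $H_{a,b}f$ converges b.a.u. for all $f\in L_2(\M)$, and in particular for $f\in\cS$. A second application of the principle extends this to $L_p(\M)$ for $1\le p<\infty$.\qed

\end{document}
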